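\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}

\begin{document}

\title{The threshold for homology torsion in random flag complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the sharp threshold at which torsion disappears from the integral homology of the random flag complex $X(n,p)$. In degree $k\geq2$ it lies at $np^{k+1}=\frac{(k-1)(k+4)}{14(k+1)}\log n$, well below the point where the rational homology vanishes. In degree one there is no torsion at any positive multiple of $\log n$.

The main step is a presentation of $H_k(X(n,p);\Z)$, valid whenever $np^{k+1}\geq\varepsilon\log n$, which involves only the faces of small degree. Throughout this range the exponent of the torsion is bounded in terms of $k$.

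For $k\geq3$ the same constant is the sharp threshold for $X(n,p)$ to be homotopy equivalent to a wedge of spheres.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with torsion in the homology of random simplicial complexes. Betti numbers of such complexes are accessible by spectral methods, which give little information on torsion. Experiments in the Linial--Meshulam model show a short burst of enormous torsion \cite{KLNP}, and \L uczak and Peled \cite{LP} conjectured that this model is torsion free away from the burst. We study the corresponding question for the random flag complex $X(n,p)$, whose faces are the cliques of the Erd\H{o}s--R\'enyi graph $G(n,p)$.

Kahle \cite{K2} proved that $H_k(X(n,p);\Q)$ vanishes at the sharp threshold $np^{k+1}=(k/2+1)\log n$. His bouquet of spheres conjecture amounts to the absence of torsion in the ranges where a single rational homology group survives. DeMarco, Hamm and Kahn \cite{DHK} found the threshold for $H_1$ with coefficients in $\Z/2$. Malen \cite{Ma} and Newman \cite{Ne} excluded torsion in high degrees by collapsing the complex. For general $k$, integral vanishing holds once $p$ is somewhat larger than $n^{-1/(2k+1)}$ \cite{K1}. The recent preprint \cite{Pre} improves this exponent and obtains bouquets of $3$-spheres.

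Here we compute the integral homology for all $np^{k+1}\geq\varepsilon\log n$. Our main interest is in the part of this range where the homology is still large.

\subsection{The torsion threshold}
An event holds \emph{with high probability} (w.h.p.) if its probability tends to $1$ as $n\to\infty$. Put
\[
c_k=\frac{(k-1)(k+4)}{14(k+1)}.
\]

\begin{theorem}\label{main}
Fix $k\geq1$ and $\varepsilon>0$, and let $X=X(n,p)$ with $np^{k+1}\geq\varepsilon\log n$. The following hold w.h.p.
\begin{enumerate}
\item If $np^{k+1}\geq(c_k+\varepsilon)\log n$, then $H_k(X;\Z)$ is torsion free.
\item If $np^{k+1}\leq(c_k-\varepsilon)\log n$, then $H_k(X;\Z)$ has a direct summand $\Z/2$.
\item The torsion of $H_k(X;\Z)$ is annihilated by a positive integer depending only on $k$.
\end{enumerate}
\end{theorem}

We have $c_1=0$, $c_2=1/7$ and $c_3=1/4$. So the analogue of the \L uczak--Peled conjecture fails for flag complexes in every degree $k\geq2$, while in degree one its conclusion holds throughout our range. We do not treat the case $np^{k+1}=o(\log n)$; see Section \ref{open}.

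\subsection{A local presentation of the homology}
For a set $F$ of $k$-faces of a complex let
\[
\cA(F)=\Z^F\big/\big\langle (\partial\sigma)|_F : \dim\sigma=k+1\big\rangle .
\]
Call two members of $F$ adjacent if they lie in a common $(k+1)$-face. Then $\cA(F)$ is the direct sum of the groups of the connected components of $F$. The \emph{degree} of a $k$-face is the number of $(k+1)$-faces containing it.

\begin{theorem}\label{structure}
Let $X$ be as in Theorem \ref{main}, and let $L$ be the set of its $k$-faces of degree less than $\lfloor\log\log n\rfloor$. Then w.h.p. $\widetilde H_j(X;\Z)=0$ for $j<k$, and
\[
H_k(X;\Z)\cong\cA(L).
\]
\end{theorem}

The components of $L$ have bounded size w.h.p. This reduces Theorem \ref{main} to an extremal problem, which has the following solution.

\begin{theorem}\label{extremal}
Let $k\geq 1$ and let $F$ be a connected set of $k$-faces in a finite flag complex, such that $\cA(F)$ has torsion. Then $|F|\geq7$. Moreover, if the $(k+1)$-faces containing at least two members of $F$ have $v$ vertices and $e$ edges in total, then
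\[
e\geq(k+1)v-\binom{k+2}{2}+3 .
\]
\end{theorem}

Both bounds are attained by the $(k-1)$-fold cone over a M\"obius band with seven triangles.

\subsection{Homotopy type}
\begin{corollary}\label{wedge}
Fix $k\geq3$ and $\varepsilon>0$. Suppose that $np^{k+1}\geq\varepsilon\log n$ and $np^{k+2}\to0$. If $np^{k+1}\geq(c_k+\varepsilon)\log n$, then w.h.p. $X(n,p)$ is homotopy equivalent to a wedge of spheres of dimensions $k$ and $k+1$. If $np^{k+1}\leq(c_k-\varepsilon)\log n$, then w.h.p. it is not homotopy equivalent to any wedge of spheres.
\end{corollary}

Above Kahle's threshold the set $L$ is empty. Thus Theorem \ref{structure} also contains the integral form of his vanishing theorem and the bouquet of spheres conjecture, as we explain at the end of Section \ref{threshold}.

\subsection{Sparse generating sets}
For $k\geq2$ the complex has far more $k$-faces than edges, so there is too little randomness for a union bound over cochains. We add vertices one at a time instead. A new vertex kills the cycles in its link, and we show that these span a definite proportion of every quotient of the group that remains to be killed. The reason is that a face of large degree takes part in many short relations, so a sparse random set of faces generates much of that group.

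The sampling argument is related to the one of Katz and Trevisan for locally decodable codes \cite{KT}. The comparison of dependent with independent samples is in the spirit of the correlation gap \cite{ADSY}. We pass from fields to $\Z$ by bounding the number of relevant primes with a determinant, following Hoffman, Kahle and Paquette \cite{HKP}; see also \cite{NP}. The connection between relative torsion, total unimodularity and M\"obius bands appears in the work of Dey, Hirani and Krishnamoorthy \cite{Dey}.

\medskip

The paper is organized as follows. Section \ref{dense} introduces the class of complexes on which we run an induction. In Section \ref{filling} we carry out the induction and prove Theorem \ref{structure}. Section \ref{bands} is deterministic and proves Theorem \ref{extremal}. Theorem \ref{main} and Corollary \ref{wedge} are deduced in Section \ref{threshold}, and Section \ref{open} lists some questions.

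\section{Dense complexes and poor faces}\label{dense}

Chain complexes are integral and augmented, and $Z_j$ denotes the group of $j$-cycles. A complex is \emph{$j$-acyclic} if it has a vertex and its reduced homology vanishes in degrees at most $j$. We write $\Lambda[U]$ for an induced subcomplex and $\rho+w$ for $\rho\cup\{w\}$.

\begin{lemma}\label{MV}
If the intersection of every nonempty subfamily of $Y_1,\dots,Y_t$ is $(j-1)$-acyclic, then so is $\bigcup Y_i$, and $Z_j(\bigcup Y_i)=\sum Z_j(Y_i)$.
\end{lemma}

\begin{proof}
Let $t=2$. The first claim follows from the Mayer--Vietoris sequence. Write a $j$-cycle as $a_1+a_2$ with $a_i$ a chain of $Y_i$. Then $\partial a_1=\partial a$ for a chain $a$ of $Y_1\cap Y_2$, and $a_1-a$ and $a_2+a$ are cycles. For larger $t$, apply induction to the complexes $Y_i$ and to the complexes $Y_i\cap Y_t$, where $i<t$.
\end{proof}

In this section and the next, $G$ is the random graph with edge probability $p$ on a set $V$ of at most $n$ vertices, and $p\leq n^{-a}$ for a fixed $a>0$. The letter $c$ denotes positive constants, which may change from line to line. We use an integer $M=M(n)$ with
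\[
M\to\infty,\qquad M\leq\sqrt{\log n}.
\]
A quantity is \emph{negligible} if it is $O(n^{-C})$ for every $C$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability.

Our statements concern arbitrary sequences of data satisfying the hypotheses with fixed constants and a fixed function $M$. Hence the bounds are uniform in the data, and we may intersect $n^{O(1)}$ such events. We often use the following observation: among $m\to\infty$ independent events of probability at most $n^{-c}$, any fixed positive proportion occurs with probability at most $2^mn^{-\Omega(m)}$, which is negligible.

\begin{definition}
Let $\Lambda$ be a complex whose faces are subsets of $V$. A set $U\subseteq V$ is \emph{$j$-typical} for $\Lambda$ if $|U|\geq n^{c}$ and, for every face $\rho$ with at most $j+1$ vertices (including $\rho=\emptyset$), we have $\rho+w\in\Lambda$ for all but $n^{-c}|U|$ of the $w\in U$. We call $\Lambda$ \emph{$j$-dense} on $V$ if $V$ is $j$-typical. The complex $X_\Lambda$ consists of the faces of $\Lambda$ which are cliques of $G$.
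\end{definition}

A typical set stays typical if we add boundedly many vertices, or pass to a subset containing a fixed proportion of it. By the Chernoff bound, a uniformly random subset of a prescribed size at least $n^c$ in a typical set is typical w.o.p. An intersection of $O(\log n)$ complexes which are $j$-dense on $V$ is $j$-dense on $V$.

Let $B\subseteq V$. A face $\rho$ of $\Lambda$ disjoint from $B$ is \emph{$B$-poor} in $\Lambda$ if fewer than $M$ vertices $w\in B$ are joined in $G$ to all of $\rho$ and satisfy $\rho+w\in\Lambda$. This depends only on the edges between $\rho$ and $B$.

\begin{lemma}\label{poor}
Let $j\geq0$, and let $B$ be $j$-typical with $|B|p^{j+1}\geq c\log n$.
\begin{enumerate}
\item Let $\eta$ be a face with $j$ vertices, disjoint from $B$. W.o.p. the edges between $\eta$ and $B$ are such that, conditionally on them, the $j$-faces $\eta+u$ with $u\notin B$ are $B$-poor independently, each with probability at most $n^{-c}$.
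\item Let $U$ be $j$-typical and disjoint from $B$. Delete from $\Lambda[U]$ all faces containing a $B$-poor $j$-face. W.o.p. the result is $j$-dense on $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $|B|p^j\geq n^a$. So w.o.p., for every $u$ with $\eta+u\in\Lambda$, at least $|B|p^j/2$ vertices $w\in B$ are joined to all of $\eta$ and satisfy $\eta+u+w\in\Lambda$. The number of these joined to $u$ is binomial with mean at least $c\log n$, and different $u$ involve different edges. This gives (1).

It follows that w.o.p., for every $\eta$, at most $n^{-c}|U|$ of the faces $\eta+u$ with $u\in U$ are poor. If $\rho$ survives the deletion and $\rho+u\in\Lambda$ does not, then $\eta+u$ is poor for one of the boundedly many $j$-element subsets $\eta$ of $\rho$. This gives (2).
\end{proof}

\section{Filling cycles}\label{filling}

In this section we prove the following result by induction on $k$.

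\begin{theorem}\label{fill}
Let $k\geq0$, let $\Lambda$ be $k$-dense on $V$, and suppose that $|V|p^{k+1}\geq c\log n$. Then w.o.p. every $k$-cycle of $X_\Lambda$ supported on faces of degree at least $M$ is a boundary.
\end{theorem}

For $k=0$ the claim is that all vertices of degree at least $M$ lie in one component. Otherwise there is a component of size $s$ with $M\leq s\leq m/2$, where $m=|V|$. The probability of this is at most
\[
\sum_{s\geq M}\binom ms s^{s-2}p^{s-1}(1-p)^{sm/3}\leq p^{-1}\sum_{s\geq M}\big(mp\,e^{1-mp/3}\big)^s,
\]
which is negligible. From now on $k\geq1$, and the theorem is assumed in all smaller degrees.

\subsection{Consequences of the induction hypothesis}

\begin{lemma}\label{slack}
Let $j<k$ and let $\Lambda$ be $j$-dense on a set $U$ with $|U|p^{j+1}\geq\log^2n$. Then $X_\Lambda$ is $j$-acyclic w.o.p.
\end{lemma}

\begin{proof}
W.o.p. every face of dimension at most $j$ has degree at least $M$. Apply Theorem \ref{fill} in degrees $0,\dots,j$.
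\end{proof}

\begin{lemma}\label{skeleton}
Let $\Lambda$ be $k$-dense and $\Lambda'\subseteq\Lambda$ be $(k-1)$-dense on a set $U$ with $|U|p^{k+1}\geq c\log n$. Delete from the $k$-skeleton of $X_{\Lambda'}$ the $k$-faces whose degree in $X_\Lambda$ is less than $M$. W.o.p. the result is $(k-1)$-acyclic.
\end{lemma}

\begin{proof}
By Lemma \ref{slack} only degree $k-1$ needs attention. Divide $U$ into nearly equal parts $U_0,\dots,U_{k+1}$. Every $(k-1)$-face misses one of $U_1,\dots,U_{k+1}$. By Lemmas \ref{MV} and \ref{slack}, w.o.p. every $(k-1)$-cycle of $X_{\Lambda'}$ is therefore a sum of cycles of the complexes $X_{\Lambda'}[U\setminus U_i]$, $i\geq1$.

Delete from $\Lambda'[U\setminus U_i]$ all faces containing a $k$-face that is $U_i$-poor in $\Lambda$. By Lemma \ref{poor} the result $\Lambda_i$ is $(k-1)$-dense w.o.p. It is independent of $G[U\setminus U_i]$, so $X_{\Lambda_i}$ is $(k-1)$-acyclic w.o.p. This complex contains all $(k-1)$-faces of $X_{\Lambda'}[U\setminus U_i]$, and its $k$-faces have degree at least $M$ in $X_\Lambda$.
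\end{proof}

Note that restoring some of the deleted $k$-faces preserves the conclusion.

\subsection{Cycles in a random link}
Let $\Lambda$ be as in Theorem \ref{fill}, and let $V=V_0\sqcup V_1$ with $|V_0|,|V_1|\geq c|V|$. Put $X_0=X_\Lambda[V_0]$. Let $Y$ be the $k$-skeleton of $X_0$ without the $k$-faces of degree less than $M$ in $X_0$. Our goal is the following.

\begin{proposition}\label{cone}
W.o.p. every $k$-cycle of $Y$ is a boundary in $X_\Lambda$.
\end{proposition}

Discard the elements of $V_1$ which are not vertices of $\Lambda$. For $x\in V_1$ put
\[
\Lambda_x=\{\rho\subseteq V_0:\rho+x\in\Lambda\}.
\]
A subset of $V_0$ which is $k$-typical for $\Lambda$ is $(k-1)$-typical for $\Lambda_x$. Let $b=\lfloor|V_0|p/8\rfloor$, so that $bp^k\geq c\log n$ and $bp^{k-1}\geq n^a$.

For a $b$-element set $B\subseteq V_0$, let $\Lambda_{x,B}$ consist of the faces of $\Lambda_x[V_0\setminus B]$ which contain no $(k-1)$-face that is $B$-poor in $\Lambda_x$. Put $Y_{x,B}=Y\cap\Lambda_{x,B}$.

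\begin{definition}
Let $A,B$ be disjoint $b$-element subsets of $V_0$. The triple $(x,A,B)$ is \emph{good} if the following hold.
\begin{enumerate}
\item[(G1)] There is a homomorphism $z:C_k(Y_{x,B})\to Z_k(Y\cap\Lambda_x)$ which is the identity on cycles, such that $z(\tau)$ uses only vertices of $A\cup B\cup\tau$ for every $k$-face $\tau$.
\item[(G2)] Every $k$-face of $Y_{x,B}$ lies in at least $M/2$ faces of $X_0$ of dimension $k+1$ all of whose $k$-faces belong to $Y_{x,B}$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{good}
For fixed $x$ and uniformly random $A,B$, the triple $(x,A,B)$ is good w.o.p.
\end{lemma}

\begin{proof}
We may fix $A$ and $B$ and assume that they are $k$-typical for $\Lambda$.

To prove (G1) we construct, for every face $\sigma$ of $Y_{x,B}$ of dimension at most $k-1$, a chain $h(\sigma)$ with
\[
\partial h(\sigma)=\sigma-h(\partial\sigma).
\]
We proceed by dimension, starting from the empty face. At each stage the right hand side is a cycle. The complex $\Lambda_{x,B}[A\cup\sigma]$ is independent of $G[A\cup\sigma]$. So by Lemmas \ref{poor} and \ref{slack}, w.o.p. all the complexes $Y_{x,B}[A\cup\sigma]$ are $(k-2)$-acyclic. For $\dim\sigma\leq k-2$ we choose $h(\sigma)$ in $Y_{x,B}[A\cup\sigma]$.

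Let $\dim\sigma=k-1$, and put $W=A\cup B\cup\sigma$ and $E=V_0\setminus W$. Delete from $\Lambda_x[W]$ all faces containing a $k$-face that is $E$-poor in $\Lambda$. The result $\Lambda^*$ is independent of $G[W]$ and is $(k-1)$-dense w.o.p. The $k$-faces of $X_{\Lambda^*}$ lie in $Y\cap\Lambda_x$.

Each $(k-1)$-face $\eta$ of $Y_{x,B}[A\cup\sigma]$ has $M$ common neighbours $w\in B$ with $\eta+w\in\Lambda_x$, and these can be selected by looking at $G[W]$. By Lemma \ref{poor}(1), w.o.p. at most half of the selected faces $\eta+w$ are $E$-poor. Hence every face of the cycle $\sigma-h(\partial\sigma)$ has degree at least $M/2$ in $X_{\Lambda^*}$. Theorem \ref{fill} in degree $k-1$, applied with $\lfloor M/2\rfloor$, provides $h(\sigma)$ in $X_{\Lambda^*}$. Now $z(\tau)=\tau-h(\partial\tau)$ satisfies (G1).

For (G2), fix a $k$-face $\tau$ of $\Lambda_x[V_0\setminus B]$ and expose the edges meeting $\tau$. If $\tau\in Y$, choose a uniformly random set $T$ of $M$ vertices $w\notin\tau$ with $\tau+w\in X_0$. A vertex $w\in T$ can fail to give a face as in (G2) only for one of the following reasons:
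\begin{itemize}
\item $w\in B$, or $\eta+w\notin\Lambda_x$ for a $k$-element set $\eta\subset\tau$;
\item $\eta+w$ is $B$-poor in $\Lambda_x$ for a $(k-1)$-element set $\eta\subset\tau$;
\item $\eta+w$ is $(V_0\setminus(\tau\cup T))$-poor in $\Lambda$ for a $k$-element set $\eta\subset\tau$.
\end{itemize}
The first reason concerns a fixed set of at most $n^{-c}|V_0|$ vertices. By symmetry, $T$ is uniformly distributed among the $M$-element subsets of $\{w\in V_0\setminus\tau:\tau+w\in\Lambda\}$. So w.o.p. this reason applies to at most $M/6$ members of $T$.

The same bound holds for the other two reasons by Lemma \ref{poor}(1), since no edge outside those meeting $\tau$ has been exposed. For the third, note that removing the $M$ vertices of $T$ does not affect the counts of order at least $n^a$ in the proof of that lemma.
\end{proof}

Put $t=\lceil\log M\rceil$ and $\delta=M^{-1/(2k+2)}$. We fix at least $c|V|/t$ disjoint \emph{blocks} of $t$ vertices in $V_1$, such that every $k$-face of $\Lambda[V_0]$ lies in $\Lambda_x$ for at least half of the members $x$ of each block. A random choice of blocks has this property w.o.p.

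\begin{lemma}\label{cover}
Let $x_1,\dots,x_t$ be a block, and let $B_1,\dots,B_t$ be uniformly random disjoint $b$-element subsets of $V_0$. Then w.o.p.
\[
Z_k(Y)=\sum_{i=1}^tZ_k(Y_{x_i,B_i}).
\]
\end{lemma}

\begin{proof}
Fix typical sets $B_i$. A $k$-face $\tau$ of $\Lambda[V_0]$ lies in $\Lambda_{x_i}[V_0\setminus B_i]$ for at least $t/2-k-1$ indices $i$. For these, the events $\tau\notin\Lambda_{x_i,B_i}$ are independent and have probability at most $n^{-c}$. So w.o.p. the complexes $Y_{x_i,B_i}$ cover the $k$-faces of $Y$.

For a nonempty set $I$ of indices let $U=V_0\setminus\bigcup_{i\in I}B_i$. By Lemma \ref{poor}, the complex $\Lambda'=\bigcap_{i\in I}\Lambda_{x_i,B_i}$ is $(k-1)$-dense on $U$ w.o.p., and it is independent of $G[U]$. By Lemma \ref{skeleton}, $Y\cap\Lambda'$ is $(k-1)$-acyclic w.o.p. Now apply Lemma \ref{MV}.
\end{proof}

Write $Z=Z_k(Y)$. Let $R_0\leq Z$ be generated by the boundaries of those $(k+1)$-faces of $X_0$ whose $k$-faces all lie in $Y$. For $x\in V_1$ let $S_x$ be the set of its neighbours in $V_0$, and put
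\[
R_x=Z_k(Y\cap\Lambda_x[S_x]).
\]
All elements of $R_0$ and $R_x$ are boundaries in $X_\Lambda$. The sets $S_x$ are independent of each other and of $G[V_0]$.

\begin{lemma}\label{gain}
W.o.p. the graph $G[V_0]$ has the following property. For every field $K$ and every quotient space $Q$ of $(Z/R_0)\otimes K$, each block contains a vertex $x$ such that the span of $R_x$ in $Q$ has expected dimension at least
\[
\frac{c\,p^{k+1}}{\delta t}\dim Q .
\]
Here the expectation is over $S_x$, and $c$ does not depend on $K$ or $Q$.
\end{lemma}

\begin{proof}
For a block $x_1,\dots,x_t$ choose uniformly random disjoint $b$-element sets $A_1,B_1,\dots,A_t,B_t$. By Lemmas \ref{good} and \ref{cover} and Markov's inequality, w.o.p. $G[V_0]$ is such that, for every block, the following has conditional probability at least $1/2$: all triples $(x_i,A_i,B_i)$ are good and the conclusion of Lemma \ref{cover} holds. Fix such a graph, and a map $z$ for every good triple.

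Let $N(x,A,B)\leq Q$ be the span of the image of $z$ if the triple is good, and zero otherwise. Since $z$ is the identity on cycles, we have $\sum_i\E\dim N(x_i,A_i,B_i)\geq\frac12\dim Q$. So some $x$ in the block satisfies
\begin{equation}\label{e1}
\E_{A,B}\dim N(x,A,B)\geq\frac{\dim Q}{2t}.
\end{equation}

Fix a good triple and write $N=N(x,A,B)$. For $S\subseteq V_0$ let $N_S$ be the span of those $z(\tau)$ with $\tau\subseteq S$. Let $S$ contain each vertex independently with probability $q=p/2$. We claim that
\begin{equation}\label{e2}
\E\dim N_S\geq c\,\delta^{-1}p^{k+1}\dim N.
\end{equation}
Take $k+1$ groups of independent copies of $S$, with $s=\lceil\delta q^{-k-1}\rceil$ copies in each. Let $N'$ be the sum of all the corresponding spaces $N_S$. Fix a $k$-face $\tau$ of $Y_{x,B}$, and assign one group to each $u\in\tau$.

W.o.p., for each $u$, at least $\delta/(2q)$ members of its group contain $\tau\setminus\{u\}$. Condition on the intersections of the copies with $\tau$, and assume that this is so. Let $\tau+w$ range over the faces given by (G2). The events that $(\tau\setminus\{u\})+w$ lies in a member of the group of $u$ are now independent for different pairs $(u,w)$. Each has probability at least $\delta/4$. So with probability at least
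\[
1-\big(1-(\delta/4)^{k+1}\big)^{M/2}=1-o(1)
\]
there is a $w$ for which all $k+1$ events occur. Since $z(\partial(\tau+w))=\partial(\tau+w)\in R_0$, this gives $z(\tau)\in N'$. Choosing a basis of $N$ among the vectors $z(\tau)$, we obtain
\[
\tfrac12\dim N\leq\E\dim N'\leq(k+1)s\,\E\dim N_S,
\]
which proves \eqref{e2}.

Finally, we may couple $S_x$ so that it contains two independent copies $S,S'$ of the random set above. With probability at least $1/2$ we have $|S'|\geq2b$. In that case choose disjoint $b$-element sets $A,B\subseteq S'$ at random. This pair is uniformly distributed and independent of $S$. If $(x,A,B)$ is good, then $z(\tau)\in R_x$ for all $\tau\subseteq S$, by (G1). The lemma follows from \eqref{e1} and \eqref{e2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cone}]
Fix $G[V_0]$ as in Lemma \ref{gain}, and let $f\leq n^{k+1}$ be the number of $k$-faces of $Y$. Divide the blocks into two halves. Start from any $Q$ as in the lemma, expose the sets $S_x$ in one half block by block, and divide by the spans of the $R_x$. The expected dimension of the final quotient is at most
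\begin{equation}\label{e3}
f\exp\Big(-\frac{c\,|V|p^{k+1}}{\delta t^2}\Big).
\end{equation}
This is negligible because $\delta t^2\to0$.

Let $R$ be the sum of $R_0$ and the groups $R_x$ from the first half. Taking $K=\Q$ shows that $Z/R$ is finite w.o.p. Each $R_x$ is the integral kernel of a matrix with entries $0,\pm1$ and at most $f$ columns. By Cramer's rule it is rationally spanned by integer vectors with entries at most $f!$ in absolute value. So $R$ contains a basis of $Z\otimes\Q$ made of such vectors. As $Z$ is saturated in $\Z^f$, the index $|Z:R|$ divides each maximal minor of this basis. Hence $|Z:R|\leq(f!)^{f+1}$, and only $n^{O(1)}$ primes $\ell$ divide it.

Now use the second half, and apply \eqref{e3} to $(Z/R)\otimes\mathbb F_\ell$ for each of these primes. W.o.p. all these spaces are killed, so $Z=R_0+\sum_xR_x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fill}]
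It suffices to treat cycles supported on faces of degree at least $2M$, since we may then replace $M$ by $\lfloor M/2\rfloor$. Divide $V$ into nearly equal parts $U_0,\dots,U_{k+3}$. For $i\geq1$ let $Y_i$ be the complex $Y$ defined using $V_1=U_i$.

A $k$-face misses at least two of $U_1,\dots,U_{k+3}$, and one of these contains at most half of the vertices of its link. So a face of degree at least $2M$ lies in some $Y_i$. By Lemma \ref{skeleton}, w.o.p. all intersections of the $Y_i$ are $(k-1)$-acyclic. By Lemma \ref{MV} our cycle is a sum of cycles of the $Y_i$, and these bound by Proposition \ref{cone}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
By \cite[Theorem 3.4]{K1},
\begin{equation}\label{kahle}
X\text{ is $k$-connected w.h.p. if }np^{2k+1}\geq(2k+2)\log n.
\end{equation}
This settles the case $p>n^{-1/(2k+2)}$, in which $L$ is empty w.h.p. Otherwise take for $\Lambda$ the full simplex, and let $M=\lfloor\log\log n\rfloor$. Let $Y$ be the $k$-skeleton of $X$ without the faces in $L$. Then w.h.p. $Y$ is $(k-1)$-acyclic by Lemma \ref{skeleton}, and hence so is $X$. The map $H_k(Y)\to H_k(X)$ is zero by Theorem \ref{fill}. The exact sequence of the pair gives $H_k(X)\cong H_k(X,Y)=\cA(L)$.
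\end{proof}

\section{M\"obius bands in flag complexes}\label{bands}

In this section we prove Theorem \ref{extremal}. Cliques with $k+2$ vertices will be called \emph{cells}, and cliques with $k+1$ vertices \emph{walls}. Two cells share at most one wall. The group $\cA(F)$ is presented by a matrix whose rows are the cells and whose columns are the walls in $F$. The order of its torsion subgroup is the greatest common divisor of the nonzero minors of largest size.

A \emph{gallery} is a sequence $\tau_0,\sigma_1,\tau_1,\dots,\sigma_s,\tau_s$ of distinct walls and cells with $\sigma_i=\tau_{i-1}\cup\tau_i$, except that we allow $\tau_s=\tau_0$. In that case it is \emph{closed}. It is \emph{tight} if no $\sigma_i$ contains a third wall of the sequence. A \emph{band} is a tight closed gallery.

At step $i$ one vertex of $\tau_{i-1}$ is replaced by another. Composing these replacements gives a bijection $\tau_0\to\tau_s$, the \emph{transport}. A closed gallery is \emph{even} or \emph{odd} according to the parity of its transport. A cochain supported on the walls of a band vanishes on $\partial\sigma_i$ exactly when step $i$ preserves its value. So the $s\times s$ matrix of a band is singular if the band is even, and has determinant $\pm2$ if it is odd.

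A family of cells is \emph{orientable} if each wall lies in at most two of them, and they can be oriented so as to induce opposite orientations on common walls. In such a family every closed gallery is even. Moreover, two galleries with the same end walls and end cells transport orientations in the same way.

Call a square submatrix \emph{critical} if its determinant is not in $\{0,\pm1\}$, but all its proper minors are. By a theorem of Camion \cite{Ca}, every row and column of a critical matrix with entries $0,\pm1$ has an even number of nonzero entries. We also note:
\begin{itemize}
\item[($*$)] The rows of a critical matrix cannot be divided into two nonempty classes which have nonzero entries in at most one common column.
\end{itemize}
Otherwise the determinant would be zero or, up to sign, a product of two proper minors. It follows that if all rows, or all columns, of a critical matrix have exactly two nonzero entries, then it is the matrix of an odd band.

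\subsection{The number of faces}

\begin{proposition}\label{seven}
If $|F|\leq6$ then $\cA(F)$ is torsion free.
\end{proposition}

\begin{proof}
Suppose there is $q$-torsion for a prime $q$. Replace $F$ by a minimal set of columns which is independent over $\Q$ and dependent modulo $q$. Then there is a cocycle modulo $q$ with support exactly $F$. In particular no cell contains exactly one member of $F$. The matrix has a critical submatrix, of order at most $6$.

We claim that this is the matrix of a band. Otherwise one of its cells $\sigma$ contains at least four of its walls. Each of these lies in another of its cells, together with one of at most two walls outside $\sigma$. A wall outside $\sigma$ is adjacent to at most two walls of $\sigma$. So there are exactly two outside walls, each joined to two walls of $\sigma$ by rows with two entries. The sixth row must join the two outside walls. Their columns then have three entries, contrary to Camion's theorem.

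Take a shortest odd band with walls in $F$, of length $s$. Let $\pi$ be the set of vertices common to all its walls. Any other vertex of the band belongs to the walls along one or more maximal cyclic intervals, which we call \emph{arcs}. At each step one arc ends and one begins. Suppose the arc beginning at step $j$ has length $\ell(j)$, so that it ends at step $\phi(j)=j+\ell(j)$. Then $\phi$ is a permutation of $\Z/s$, and $1\leq\ell(j)\leq s-2$ because the cells are distinct.

We have $\sum\ell(j)=rs$, where $r=k+1-|\pi|$. The transport permutes the $r$ vertices of $\tau_0\setminus\pi$ with as many cycles as $\phi$ has. Its sign is therefore $(-1)^{s-r}\operatorname{sgn}\phi$. Since the band is odd, $r\geq2$.

\emph{Case $s\leq5$.} If all lengths equal $s-2$, the formula shows that the band is even. This leaves $s=5$ and $r=2$. Then $j\mapsto\phi(j)-2$ is a product of disjoint transpositions of neighbours, and their number is $0$ or $2$.

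With two transpositions the lengths are $3,1,3,1,2$. Omitting $\pi$, the walls are $ae,ab,ac,cd,ce$. The cell $ace$ contains three of them, contrary to tightness.

With no transpositions the walls are $\pi\cup\{i,i+1\}$ for $i\in\Z/5$, and all the vertices are pairwise joined. Each of the five cells $\pi\cup\{i,i+1,i+3\}$ contains exactly one of these walls. So all five must contain a sixth member of $F$. This is impossible, as their intersection is $\pi$.

\emph{Case $s=6$.} Now $F$ is the set of walls of the band, so $q=2$, and every cell contains an even number of them. A cell outside the band cannot contain two consecutive walls. If it contained two others, it would split the band into two shorter bands, one of them odd. So $\sigma_i$ and $\sigma_{i+1}$ are the only cells containing $\tau_i$.

If some $\sigma_i\cup\sigma_{i+1}$ were a clique, it would follow step by step that the whole band lies in this clique. Its cells form the boundary of a simplex, which is orientable. Hence the vertex leaving at step $i$ is not joined to the vertex entering at step $i+1$. Their arcs neither meet nor abut, and so
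\[
\ell(j)+\ell(\phi(j)+1)\leq4\qquad\text{for all }j.
\]
Summing gives $r=2$, with equality for every $j$. Thus $j\mapsto\phi(j)+1$ is a fixed point free involution of $\Z/6$, which is an odd permutation. So $\phi$ is even, and the band is even, a contradiction.
\end{proof}

\subsection{The number of edges}
Consider a family of cells which is connected through common walls. If it has $v$ vertices and $e$ edges, its \emph{excess} is
\[
\xi=e-(k+1)v+\binom{k+2}2 .
\]
Build the family one cell at a time, each new cell sharing a wall with an earlier one. A step either \emph{stacks}, that is, adds a new vertex joined to a wall, or it adds no vertex and some number of \emph{extra} edges. The excess is the total number of extra edges. In particular it is nonnegative, and it cannot decrease when the family is enlarged.

A \emph{wheel} is the join of a $k$-element clique with a cycle of length at least $3$, its \emph{rim}. The cells of a wheel form an orientable family. A \emph{stacked wheel} is a graph obtained from a wheel by repeated stacking. Since the last stacked cell has only one wall in common with other cells, every closed gallery in a stacked wheel lies in the wheel.

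Let $T$ be obtained from one cell by repeated stacking. By induction, the common neighbours of two nonadjacent vertices of $T$ form a clique, and the common neighbours of a $k$-element clique induce a tree. Suppose nonadjacent vertices $u,w$ are both joined to a $k$-element clique $\rho$. The join of $\rho$ with the path from $u$ to $w$ in the corresponding tree is a connected family of cells. As $T$ has excess zero, it is obtained from this family by stacking. So $T+uw$ is a stacked wheel. In particular every family of excess one spans a stacked wheel.

\begin{lemma}\label{transport}
Consider a tight gallery in a stacked wheel from $N+u$ to $N+w$, where $|N|=k$ and $u\neq w$. Its transport differs by an even permutation from the bijection fixing $N$.
\end{lemma}

\begin{proof}
This is clear for a gallery with one cell, so assume that it is longer. Let $y$ be the last stacked vertex, if there is one. If $y$ occurs in the gallery, it lies in exactly one of its walls, and that wall is at an end. Thus $y\in\{u,w\}$ and the corresponding step fixes $N$. Deleting this step and the vertex $y$, we reduce by induction to a wheel, with central clique $\rho$.

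If $u$ and $w$ are joined, then by tightness the cell $N+u+w$ is not in the gallery. Adding it gives a closed gallery, which is even. Otherwise $u,w$ are nonadjacent vertices of the rim. If $N=\rho$, every step fixes $N$. If not, $N$ is obtained from $\rho$ by replacing one vertex with a common neighbour $y$ of $u,w$ on the rim. Each end wall then lies in only one cell. So we may compare with the gallery of length two through $\rho+y$, which fixes $N$.
\end{proof}

\begin{lemma}\label{three}
A band of excess at most $2$ is even.
\end{lemma}

\begin{proof}
Let $H$ be the graph spanned by the band. Every vertex lies in two of its cells, and so has at least $k+2$ neighbours. Hence the last step that adds edges does not stack. If $\xi=1$ the band lies in a wheel, so assume that $\xi=2$.

We claim that $H=H'+uw$, where $H'$ is a stacked wheel and the set $N$ of common neighbours of $u,w$ contains a $k$-element clique. This is clear if the last step adds one edge. Suppose it adds two edges $uw,u'w$ to a graph $T$ of excess zero. If one of these pairs has at least $k$ common neighbours in $T$, we add that edge first and obtain the claim. Otherwise the new cell is the only one containing $uw$ or $u'w$. It then has only one wall in common with other cells, which is impossible in a band.

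If $|N|=k$, then $N+u+w$ is the only cell containing $uw$. The rest of the band is a tight gallery in $H'$ from $N+u$ to $N+w$, and Lemma \ref{transport} applies.

Let $|N|>k$. Then $H$ is obtained from a stacked wheel $H''$ by adding a vertex $y$ joined to a cell $\sigma$. Indeed, if $H'$ has stacked vertices, the last one must be $u$ or $w$, and we take it for $y$. If $H'$ is a wheel, we take a common neighbour of $u,w$ on the rim.

Cut the band at its walls lying in $\sigma$. Each piece either lies in $H''$ or consists of cells containing $y$, and the second kind occurs. If no cell of $H''$ other than $\sigma$ is used, the band lies in the boundary of the simplex $\sigma+y$, and is even. Otherwise $\sigma$ is not used, by tightness. Each piece in $H''$ then forms a closed gallery together with $\sigma$, so these pieces and $\sigma$ lie in the wheel of $H''$. The band thus lies in the family obtained from this wheel by subdividing $\sigma$ at $y$. This family is orientable.
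\end{proof}

\begin{proof}[Proof of Theorem \ref{extremal}]
In view of Proposition \ref{seven}, it suffices to show that the cells of a critical submatrix have excess at least $3$. If every column has two entries, they form an odd band, and Lemma \ref{three} applies.

Otherwise some wall $\tau$ lies in four of these cells, say $\tau+a_1,\dots,\tau+a_4$. By ($*$) we can build the family starting from $\tau+a_1$ and attaching each cell along a wall other than $\tau$. For $i\geq2$ consider the step at which the clique $\tau+a_i$ receives its last edge. If this step stacked, it would stack $a_i$ on $\tau$, which we have excluded. So each of $a_2,a_3,a_4$ is joined to $\tau$ by an extra edge.
\end{proof}

We also need an upper bound for the torsion.

\begin{lemma}\label{order}
Let $F$ be connected, with $|F|\geq2$, and let $\xi$ be the excess of the cells containing at least two members of $F$. Then the torsion subgroup of $\cA(F)$ has order at most $(k+2)^{\beta}$, where $\beta=2\xi\binom{k+1+\xi}{k+1}$.
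\end{lemma}

\begin{proof}
Build this family as above and order the vertices by appearance. Each vertex has at most $k+1+\xi$ earlier neighbours. If a cell of the family is neither the first nor a stacked one, then its last vertex lies on an extra edge. So there are at most $\beta$ such cells. The incidence graph of the other rows of the matrix is a forest, so all their minors are $0$ or $\pm1$. Expanding a minor along the exceptional rows gives the bound.
\end{proof}

\section{The torsion threshold}\label{threshold}

Write $D=np^{k+1}$. If $D\geq C\log n$ for a large constant $C$, then $L$ is empty w.h.p., and $H_k(X;\Z)=0$. So assume that $\varepsilon\log n\leq D\leq C\log n$.

Fix $m$ distinct $(k+1)$-element subsets of a bounded set of vertices. An outside vertex is joined to the whole of at least one of them with probability $mp^{k+1}(1-O(p))$. So the probability that there is no such vertex is $(1+o(1))e^{-mD}$. The probability that there are at most $m\log\log n$ of them is $n^{o(1)}e^{-mD}$. Consequently, for a fixed graph of excess $\xi$ with $m$ marked walls, the expected number of copies whose marked walls all lie in $L$ is at most
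\begin{equation}\label{moment}
n^{v+o(1)}p^e\,\mathrm{e}^{-mD}=n^{\frac{k+2}2-\frac{\xi}{k+1}+o(1)}\,\mathrm{e}^{-mD}.
\end{equation}
Note that $\frac{k+2}2-\frac3{k+1}=7c_k$.

\begin{proof}[Proof of Theorem \ref{main}]
Take a constant $m_0>\max(2,(k+2)/\varepsilon)$. By \eqref{moment}, w.h.p. $L$ has no connected subset of size $m_0$. So only finitely many types of components need to be considered. By Theorem \ref{structure}, $H_k(X;\Z)$ is the direct sum of their groups.

By Theorem \ref{extremal}, a component with torsion has $m\geq7$ and $\xi\geq3$. The expected number of these is at most $n^{7c_k+o(1)}e^{-7D}$, which proves (1). Also by \eqref{moment}, w.h.p. every component with at least two faces has $\xi<\binom{k+2}2$. Lemma \ref{order} now gives (3).

For (2) we have $k\geq2$. Let $J$ be the join of a $(k-1)$-element clique $\pi$ with the graph on $\Z/7$ in which $i$ is joined to $i\pm1$ and $i\pm2$. Its cells are the sets $\pi\cup\{i,i+1,i+2\}$, and its excess is $3$. Mark the seven walls $\tau_i=\pi\cup\{i,i+1\}$. The cells give the relations $\tau_i+\tau_{i+1}=0$, which present $\Z/2$.

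Let $N$ count the labelled copies of $J$ in which no outside vertex is joined to the whole of a marked wall. Then $\E N=n^{7c_k+o(1)}e^{-7D}\to\infty$. Disjoint pairs of copies contribute at most $(1+o(1))(\E N)^2$ to $\E N^2$. Pairs sharing $v'\geq1$ vertices, $e'$ edges and $m'$ marked walls contribute
\[
O\big((\E N)^2\,n^{-v'}p^{-e'}\mathrm{e}^{m'D}\big).
\]
Suppose that, in the first copy, the shared vertices are $i$ vertices of $\pi$ and $j$ vertices of $\Z/7$. The latter span at most $2j$ edges, so
\[
(k+1)v'-e'\geq(k+1)i-\binom i2+(k-1-i)j>0 .
\]
If $m'>0$, then $i=k-1$ and the middle expression equals $7(k+1)c_k$. In all cases the contribution is $o((\E N)^2)$. By Chebyshev's inequality, $N\geq\E N/2$ w.h.p.

The expected number of these copies which span a further edge, or contain a further member of $L$, is at most $(O(p)+n^{o(1)}e^{-D})\E N=o(\E N)$. So w.h.p. some copy has neither property. Its marked walls form a component of $L$ with group $\Z/2$.
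\end{proof}

\begin{proof}[Proof of Corollary \ref{wedge}]
Newman \cite[Section 2]{Ne} proved that if $d\geq1$ and $np^{d+1}\to0$, then w.h.p. $X$ collapses to a complex of dimension at most $d$. We apply this with $d=k+1$. By \eqref{kahle}, $X$ is simply connected w.h.p. By Theorem \ref{structure} its reduced homology is concentrated in degrees $k$ and $k+1$, and the top group is free. Hence $X$ is homotopy equivalent to a wedge of a Moore space for $H_k(X;\Z)$ and $(k+1)$-spheres. Now apply Theorem \ref{main}.
\end{proof}

\noindent\textbf{Remark.} For $D=\Theta(\log n)$ we have $\E|L|\leq n^{k/2+1+o(1)}e^{-D}$. So $H_k(X;\Z)=0$ w.h.p. whenever $D\geq(k/2+1+\varepsilon)\log n$. Let $d\geq3$ and $p=n^{-\alpha}$ with $1/(d+1)<\alpha<1/d$. Then $X$ is w.h.p. simply connected and $(d-1)$-acyclic, and it collapses to dimension $d$. It is therefore homotopy equivalent to a bouquet of $d$-spheres. This is Kahle's conjecture in the form stated in \cite[Section 4]{Ma}.

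\section{Open problems}\label{open}

\subsection{Smaller densities}
The hypothesis $np^{k+1}\geq\varepsilon\log n$ makes poor faces polynomially rare, and we use this throughout Section \ref{filling}. The bound in Theorem \ref{main}(3), however, does not depend on $\varepsilon$.

\begin{problem}
Is the exponent of the torsion in $H_k(X(n,p);\Z)$ bounded w.h.p. whenever $np^{k+1}\to\infty$? Is $H_1(X(n,p);\Z)$ torsion free w.h.p. whenever $np^2\to\infty$?
\end{problem}

\subsection{Other primes}
By Theorem \ref{main}(3), for each $k$ only finitely many primes occur in our range.

\begin{problem}
For an odd prime $q$, find the least $k$ for which $q$-torsion occurs at some positive multiple of $\log n$, and the threshold at which it disappears.
\end{problem}

\subsection{Expansion}
Our argument concerns exact cycles and gives no useful bound on the size of their fillings.

\begin{problem}
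Suppose that $np^{k+1}\geq C\log n$ for a large constant $C$. Is the $(k+1)$-skeleton of $X(n,p)$ w.h.p. a coboundary expander over $\Z/2$, with a constant independent of $n$?
\end{problem}

\begin{thebibliography}{99}

\bibitem{ADSY} S. Agrawal, Y. Ding, A. Saberi and Y. Ye, Correlation robust stochastic optimization, Proceedings of SODA 2010.

\bibitem{Ca} P. Camion, Characterization of totally unimodular matrices, Proc. Amer. Math. Soc. 16 (1965), 1068--1073.

\bibitem{DHK} B. DeMarco, A. Hamm and J. Kahn, On the triangle space of a random graph, arXiv:1207.6717.

\bibitem{Dey} T. K. Dey, A. N. Hirani and B. Krishnamoorthy, Optimal homologous cycles, total unimodularity, and linear programming, SIAM J. Comput. 40 (2011).

\bibitem{HKP} C. Hoffman, M. Kahle and E. Paquette, The threshold for integer homology in random $d$-complexes, Discrete Comput. Geom. 57 (2017).

\bibitem{K1} M. Kahle, Topology of random clique complexes, Discrete Math. 309 (2009), arXiv:math/0605536.

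\bibitem{K2} M. Kahle, Sharp vanishing thresholds for cohomology of random flag complexes, Ann. of Math. 179 (2014), arXiv:1207.0149.

\bibitem{KLNP} M. Kahle, F. Lutz, A. Newman and K. Parsons, Cohen--Lenstra heuristics for torsion in homology of random complexes, Exp. Math. 29 (2020).

\bibitem{KT} J. Katz and L. Trevisan, On the efficiency of local decoding procedures for error-correcting codes, Proceedings of STOC 2000.

\bibitem{LP} T. \L uczak and Y. Peled, Integral homology of random simplicial complexes, Discrete Comput. Geom. 59 (2018).

\bibitem{Ma} G. Malen, Collapsibility of random clique complexes, arXiv:1903.05055.

\bibitem{Ne} A. Newman, One-sided sharp thresholds for homology of random flag complexes, arXiv:2108.04299.

\bibitem{NP} A. Newman and E. Paquette, The integer homology threshold in $Y_d(n,p)$, preprint, 2018.

\bibitem{Pre} Integer homology of random flag complexes and bouquets of 3-spheres, preprint, arXiv:2612.49161.

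\end{thebibliography}

\end{document}
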